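\documentclass[a4paper]{article}
\usepackage[margin=2.4cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{mydef}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\an}{\mathrm{an}}
\newcommand{\temp}{\mathrm{temp}}
\newcommand{\sw}{\mathrm{sw}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Isom}{\mathrm{Isom}}
\newcommand{\Fp}{\mathbf{F}_p}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\DD}{\mathfrak{D}}

\title{\bf Skeletal filtrations determine a non-archimedean curve\\ in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove an anabelian theorem for non-isotrivial hyperbolic curves over the algebraic closure of $\Fp((t))$ that uses no Galois action. An isomorphism between their geometric fundamental groups (tame at the marked points) comes from a unique semilinear isomorphism of curves as soon as it preserves the toric ranks of all coverings. It follows that every isomorphism of geometric tempered fundamental groups is geometric, and that the absolute Galois group of $\Fp((t))$ is the group of pure outer automorphisms of the tempered group of $\mathbf{P}^1\setminus\{0,1,t,\infty\}$. The main step is a local-to-global theorem: the Galois group of every Berkovich point and the fundamental group of every affinoid domain inject into the fundamental group of the curve.
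\end{abstract}

\section{Introduction}

Let $F=\Fp((t))$ and let $K$ be the completion of an algebraic closure $\overline F$. Consider a hyperbolic marked curve $(X,D)$ over $K$ that is defined over $\overline F$. We write $\pi(X,D)$ for the profinite group that classifies the coverings of $X$ which are \'etale outside $D$ and tamely ramified over $D$. For $D=\emptyset$ this is the full \'etale fundamental group. Helminck \cite{Hel} showed that the residually tame quotient of this group is the fundamental group of a metrized complex, and he filtered it by decomposition and inertia groups. That quotient depends only on the reduction of $(X,D)$. In this paper we show that the same filtration, placed on the whole of $\pi(X,D)$ and on its open subgroups, determines the curve and the valued field $K$.

To state the result, let $Y\to X$ be a connected covering and let $\pi_Y\subset\pi(X,D)$ be its open subgroup. We denote by $\DD(Y)\subset\pi_Y$ the decomposition group of a skeleton of $Y$. Thus $\pi_Y/\DD(Y)$ classifies the topological coverings of $Y^{\an}$, and it is the profinite completion of a free group \cite[Theorem 1.3]{Hel}. The rank of this free group is the \emph{toric rank} of the Jacobian of $Y$. For two marked curves, we let $\Isom_c((X_1,D_1),(X_2,D_2))$ be the set of isomorphisms of schemes $X_1\to X_2$ that map $D_1$ onto $D_2$ and induce a continuous automorphism of $K$. We call $(X,D)$ \emph{non-isotrivial} if it cannot be defined over $\overline{\mathbf F}_p$.

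\begin{theorem}\label{Main}
Let $(X_1,D_1)$ and $(X_2,D_2)$ be non-isotrivial hyperbolic marked curves defined over $\overline F$, and let $\alpha:\pi(X_1,D_1)\to\pi(X_2,D_2)$ be an isomorphism of profinite groups. The following are equivalent.
\begin{enumerate}
\item Coverings that correspond under $\alpha$ have the same toric rank.
\item $\alpha(\DD(Y_1))=\DD(Y_2)$ whenever $Y_1$ and $Y_2$ correspond under $\alpha$.
\item Up to an inner automorphism, $\alpha$ is induced by an element of $\Isom_c((X_1,D_1),(X_2,D_2))$.
\end{enumerate}
The element in (3) is unique.
\end{theorem}

The filtration is built into Andr\'e's tempered fundamental group $\pi^{\temp}(X,D)$, whose definition we recall in Section \ref{Notation}. We obtain the analogue of Grothendieck's isomorphism conjecture for this geometric group.

\begin{theorem}\label{Tempered}
For curves as in Theorem \ref{Main}, the natural map
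\begin{equation}
\Isom_c((X_1,D_1),(X_2,D_2))\longrightarrow\Isom(\pi^{\temp}(X_1,D_1),\pi^{\temp}(X_2,D_2))/\mathrm{Inn}
\end{equation}
is a bijection.
\end{theorem}

\begin{cor}\label{Galois}
The group $\Gal(F^{\mathrm{sep}}/F)$ is isomorphic to the group of outer automorphisms of $\pi^{\temp}(\mathbf P^1,\{0,1,t,\infty\})$ that preserve each of the four conjugacy classes of inertia groups.
\end{cor}

Isotrivial curves have to be excluded. All their coverings have good reduction, and the continuous automorphisms of $K$ over $\overline{\mathbf F}_p$ act trivially on their fundamental groups. A non-isotrivial curve, on the other hand, has as much wild ramification as possible.

\begin{theorem}\label{Injective}
Let $(X,D)$ be a non-isotrivial hyperbolic marked curve defined over $\overline F$.
\begin{enumerate}
\item For every $x\in X^{\an}\setminus D$, the map $\Gal(\HH(x)^{\mathrm{sep}}/\HH(x))\to\pi(X,D)$ is injective.
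\item For every connected compact analytic domain $U\subset X^{\an}\setminus D$, the map $\pi_1(U)\to\pi(X,D)$ is injective. Here $\pi_1(U)$ classifies all finite \'etale coverings of $U$.
\end{enumerate}
\end{theorem}

For instance, every smooth proper curve over $\overline{\mathbf F}_p$ is a residue curve of some covering of $(X,D)$.

The proofs run as follows. Theorems of Tamagawa and Yang provide one $\Z/p$-covering with wild ramification. We place it at the centre of a tree-shaped covering of $X$ and lift it to a $\Z/p^n$-covering. The conductor grows exponentially in $n$, whereas along some branch it decays only linearly. This produces Artin--Schreier classes with very large conductor far out in the tree. A free group acts on the tree, and a counting argument over a local field shows that a sum of translates of such a class has a critical point in any prescribed disk. A gluing argument then gives Theorem \ref{Injective}. Once every Artin--Schreier covering of every affinoid is visible in $\pi(X,D)$, we recover the topology and the metric of $X^{\an}$. Finally, we recover a rational function $g$ from the coverings $w^p-w=ag^pz$ with $|a|\to\infty$.

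Section \ref{Prelim} collects what we need on differential forms and conductors. Section \ref{Gluing} contains the gluing argument and Section \ref{Disks} the construction of wild coverings. We prove Theorem \ref{Injective} in Section \ref{Decomposition} and the remaining results in Section \ref{Reconstruction}.

\subsection{Connections}

The earlier anabelian results on tempered groups that we know of concern curves over $\overline{\mathbf Q}_p$. Mochizuki \cite{Moc} recovered the dual graph of the stable reduction. Lepage recovered its metric for Mumford curves \cite{Lep10}. He also recovered the underlying topological space of the Berkovich curve under the hypothesis of resolution of nonsingularities, and the parameter of a punctured Tate curve up to conjugation \cite{Lep13}; see also \cite{Lep23}. Andr\'e \cite{AndGT} embedded $\Gal(\overline{\mathbf Q}_p/\mathbf Q_p)$ in a group of outer automorphisms of the tempered group of $\mathbf P^1\setminus\{0,1,\infty\}$, and Tsujimura \cite{Tsu} constructed a retraction. Corollary \ref{Galois} is an equal characteristic counterpart in which the two groups are equal. We prove nothing here in mixed characteristic.

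The last assertion of Theorem \ref{RNS} is an equal characteristic form of resolution of nonsingularities. Over $\overline{\mathbf Q}_p$ this property was introduced by Tamagawa \cite{TamRNS}, and it was proved by Lepage for Mumford curves \cite{Lep13} and by Mochizuki and Tsujimura in general \cite{MT}. We take from Lepage the idea that zeros of differential forms create new components, and the use of the splitting loci of wild torsors to measure distances. The $p$-adic arguments rely on $\mu_{p^n}$-torsors, which are not \'etale in our setting.

Lemma \ref{Sheet} is modelled on the coverings with an exterior sheet constructed over $\overline{\mathbf Q}_p$ in \cite{OAI}. Toric ranks and a numerical criterion for preserving dual graphs are used by Porowski \cite{Por} for prime-to-$p$ fundamental groups; compare Lemma \ref{Toric}. Our last step, from divisors to the field structure, follows a familiar pattern that goes back to Uchida \cite{Uch}.

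\section{Preliminaries}\label{Prelim}

In this section we fix our notation and relate the conductor of an Artin--Schreier covering to the norm of a differential form.

\subsection{Curves and their fundamental groups}\label{Notation}

We use the following conventions, and we refer to \cite{BPR} for the structure of analytic curves.
\begin{enumerate}
\item The residue field of $K$ is $k=\overline{\mathbf F}_p$, and $\log|K^*|=\mathbf Q$.
\item A point $x$ of type $2$ has a residue curve $C_x$ of genus $g(x)$. The \emph{total genus} of a connected subset of a curve is its first Betti number plus the sum of the genera of its points.
\item For a skeleton $\Sigma$ with retraction $\tau$, we put $K_\Sigma(x)=2g(x)-2+\mathrm{valence}(x)$. The Laplacian $\Delta u(x)$ of a piecewise linear function on $\Sigma$ is the sum of its outgoing slopes at $x$.
\item A smooth proper connected curve \emph{satisfies $(*)$} if it has genus at least $2$, is defined over $\overline F$ and is non-isotrivial.
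\end{enumerate}

The \'etale coverings and the automorphisms of an isotrivial curve of genus at least $2$ are defined over $k$. Hence $(*)$ passes to connected \'etale coverings. For the same reason, if $(X,D)$ is as in Theorem \ref{Injective}, then any Galois covering of genus at least $2$ that ramifies over every point of $D$ satisfies $(*)$.

A Galois \'etale covering of degree prime to $p$ is trivial on an open disk and is a union of Kummer coverings on an open annulus \cite[Theorems 6.3.2 and 6.3.5]{Ber}. Finite \'etale analytic coverings can be glued along open subsets, and on a proper curve they are algebraic. We use these facts without comment.

For a Galois covering $Y$ of $(X,D)$, let $Y^\infty$ be the universal topological covering of $Y^{\an}$. The group $\Gal(Y^\infty/X)$ is virtually free, with profinite completion $\pi(X,D)/\DD(Y)$. Following \cite{And}, we set
\begin{equation}
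\pi^{\temp}(X,D)=\varprojlim_Y\Gal(Y^\infty/X).
\end{equation}
This prodiscrete group is a dense subgroup of its profinite completion $\pi(X,D)$.

\subsection{Differential forms and conductors}

Let $x$ be of type $2$, and choose $z\in\HH(x)$ of norm $1$ whose reduction is not a $p$-th power. The \emph{K\"ahler norm} is $|f\,dz|_x=|f|_x$. Since $1,z,\dots,z^{p-1}$ is an orthonormal basis of $\HH(x)$ over $\HH(x)^p$, we have
\begin{equation}\label{Distance}
|dh|_x=\min_{a\in\HH(x)}|h-a^p|_x .
\end{equation}
In particular the norm does not depend on $z$, and a non-zero exact form, rescaled to norm $1$, reduces to a non-zero exact form on $C_x$. At a vertex of a semistable model this is the norm defined by the relative dualizing sheaf.

We recall the slope formula for forms, see \cite{CTT,TT}. The function $\log|\omega|$ is piecewise linear with integer slopes. Its slope at $x$ in the direction $v\in C_x(k)$ is $-1-\mathrm{ord}_v(\tilde\omega)$, where $\tilde\omega$ is the rescaled reduction. If $\omega$ is regular, then the slopes in the directions leaving a skeleton $\Sigma$ are at most $-1$, and
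\begin{equation}\label{Slope}
\Delta\log|\omega|+K_\Sigma=\tau_*\mathrm{div}(\omega)\geq0 .
\end{equation}

\begin{mydef}{\it (Different and conductor)}
For a finite \'etale Galois covering $\phi$ and a point $x$ of type $2$, we put $\delta(x)=\log|\omega|_x-\log|\phi^*\omega|_y$, where $y$ lies over $x$ and $\omega\neq0$. If the covering is given by a class $c\in H^1(U,\Fp)$, then its \emph{conductor} is $\sw_c=\frac{p}{p-1}\delta$.
\end{mydef}

The function $\delta$ is the logarithmic different of \cite{CTT}. It is non-negative, piecewise linear and additive in towers. The field $\HH(x)$ is stable, and $\delta(x)=0$ if and only if the residue extension at $x$ is separable.

\begin{lemma}\label{Different}
On any skeleton $\Sigma$ of the base we have $\Delta\delta\geq-\max(K_\Sigma,0)$. If the base is proper of genus $g\geq2$, then $\delta$ is $(2g-1)$-Lipschitz.
\end{lemma}
\begin{proof}
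Enlarge $\Sigma$ until its inverse image is a skeleton, subtract the two instances of \eqref{Slope}, and retract back to $\Sigma$. This gives
\begin{equation}\label{RH}
\Delta\delta(x)=-K_\Sigma(x)+\frac1{\deg\phi}\sum_G\bigl(2g(G)-2+n(G)\bigr).
\end{equation}
Here $G$ runs over the components of $\phi^{-1}(\tau^{-1}(x))$, $g(G)$ is the total genus, and $n(G)$ is the number of branches of $\phi^{-1}(\Sigma)$ that leave $G$. As $n(G)$ is at least the valence of $x$, the summands are non-negative if $K_\Sigma(x)\geq0$ and are at least $K_\Sigma(x)$ otherwise. This proves the inequality.

Now let $\Sigma$ be the minimal skeleton with one segment attached. The negative part of $\Delta\delta$ has mass at most $2g-1$, and this bounds all slopes.
\end{proof}

We say that $h$ \emph{represents} $c$ if the covering is $w^p-w=h$. Every class on an affinoid has a representative.

\begin{lemma}\label{Conductor}
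Let $c\in H^1(U,\Fp)$ and let $x\in U$ be of type $2$.
\begin{enumerate}
\item If $\sw_c(x)>0$, then $c$ has representatives of least norm in $\HH(x)$. They satisfy $\log|h|_x=\log|dh|_x=\sw_c(x)$.
\item Let $h$ be any representative. If one of $e^{\sw_c(x)}$ and $|dh|_x$ exceeds $\max(1,|h|_x^{1/p})$, then they are equal.
\item Along a path that runs into a disk contained in $U$, the conductor is convex, and it has slope at most $-1$ while it is positive. A class with conductor zero on an open disk or annulus is trivial.
\item Suppose that $\sw_c(x)>0$ and that $\sw_c$ has slope $-\sigma$ into an open disk $B\subset U$ attached at $x$. Then the covering of $B$ has total genus $(p-1)(\sigma-1)/2$.
\item If $U$ is a strict affinoid, then $c$ has a representative with $\|h\|_U\leq C_U\exp(\max\sw_c)$, where $C_U$ depends only on $U$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $|h|_x>\max(1,|dh|_x)$, choose $a$ as in \eqref{Distance} and replace $h$ by $h-a^p+a$, which has norm at most $\max(|dh|_x,|h|_x^{1/p})$. If this process reaches $|h|_x=|dh|_x>1$, then $h$ has least norm. In this case $dw=-dh$ has norm $|h|_x^{1/p}$ upstairs, so that $\sw_c(x)=\log|h|_x$. Otherwise there are representatives of norm at most $1+\epsilon$ for every $\epsilon>0$. Since $w^{p-1}$ has trace $-1$, the trace map then has norm $1$, and by stability the residue extension is separable. This proves (1). The process changes $dh$ by a form of norm at most $\max(1,|h|_x^{1/p})$, which proves (2).

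On a closed disk or annulus, $c$ is represented by a polynomial or a Laurent polynomial whose exponents are prime to $p$. The conductor at radius $r$ is then $\log^+\max|a_j|r^j$, and (3) follows. For (4), apply \eqref{RH} at a leaf in $B$ close to $x$. It reads $(1-1/p)\sigma=1+(2g-1)/p$.

For (5), note that $d$ is a map of finite $\OO(U)^p$-modules with kernel $\OO(U)^p$, so it is strict. Hence for every $h$ there is an $a$ with $\|h-a^p\|\leq\min(\|h\|,C\|dh\|)$, where $C\geq1$ depends only on $U$. Take a representative whose norm is at most twice the infimum. Comparing it with $h-a^p+a$ and using (2), we get $\|h\|\leq2C\max(\exp(\max\sw_c),\|h\|^{1/p})$.
\end{proof}

\begin{lemma}\label{Growth}
Consider a $\Z/p^n$-covering whose $\Z/p$-quotient has conductor $s>0$ at $x$. Then $\delta(x)\geq\frac12(3/2)^{n-1}s$.
\end{lemma}
\begin{proof}
It suffices to show that the conductor grows by a factor of at least $3/2$ from one layer to the next. Let $L_0\subset L_1\subset L_2$ be cyclic of degree $p^2$ with generator $\sigma$. Write $L_1=L_0(w)$ with $w^p-w=h$ of least norm and $\sigma w=w+1$. Write $L_2=L_1(v)$ with $v^p-v=g$.

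The element $\theta=\sigma v-v$ lies in $L_1$, and its trace to $L_0$ is $\sigma^pv-v\in\Fp^*$. The basis $1,w,\dots,w^{p-1}$ is orthogonal and only $w^{p-1}$ has non-zero trace. Thus $|\theta|\geq|w|^{p-1}$. The same basis shows that $|\sigma g-g|\leq|g|/|w|$. Since $\sigma g-g=\theta^p-\theta$, we find $|g|\geq|h|^{p-1+1/p}\geq|h|^{3/2}$.
\end{proof}

\section{Gluing coverings along an annulus}\label{Gluing}

In this section $X$ is a proper curve of genus at least $2$. We show that a disk over which some \'etale covering is not a union of disks can play the role of a marked point.

\begin{mydef}{\it (Global coverings and resolved disks)}
A finite \'etale covering of a connected analytic domain $U\subset X^{\an}$ is \emph{global} if it becomes trivial after pulling back along some finite \'etale covering of $X$. An open disk $B\subset X^{\an}$ is \emph{resolved} if some finite \'etale covering of $X$ has a component over $B$ that is not an open disk.
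\end{mydef}

A disk that contains a resolved disk is resolved. So is a disk with a connected global covering of positive total genus.

\begin{lemma}\label{Sheet}
Let $B$ be resolved. There are a closed disk $B^-\subset B$ and a connected finite \'etale covering $Z\to X$ of degree greater than $1$ with a section over $U=X^{\an}\setminus B^-$. Consequently $Z^{\an}=U\cup R$, where $R$ is a connected open set of positive total genus and $U\cap R$ is the annulus $A=B\setminus B^-$.
\end{lemma}
\begin{proof}
Let $W\to X$ be Galois with group $G$, and let $W_B$ be a component over $B$ that is not a disk. Choose $B^-$ so large that $W$ is a union of annuli over $A$. Let $I\subset G$ be the stabilizer of one such annulus in $W_B$.

If $W_B$ has more than one end, put $W'=W_B$. Otherwise $W_B$ has positive total genus. Closing its end by a disk, we see that it has a connected cyclic covering of prime degree different from $p$ that splits over $A$. We then let $W'$ be the Galois closure of this covering over $B$. In both cases $W'\to B$ is connected and Galois, with a group $G'$ that strictly contains $I$. Over $A$, the torsors $W$ and $W'$ are induced from the same $I$-torsor.

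The group $G*_IG'$ is virtually free, so it has a finite quotient $Q$ into which the set $G\cup G'$ injects. Glue the $Q$-torsor induced by $W$ over $U$ to the one induced by $W'$ over $B$. The associated covering with fibre $Q/G$ has a section over $U$, given by the trivial coset. The component $Z$ that contains this section has degree at least $[G':I]>1$. The total genus of $R$ is $g(Z)-g(X)>0$.
\end{proof}

\begin{prop}\label{TameGlobal}
Suppose that every open disk in $X^{\an}$ is resolved. Let $V\to X$ be a tamely ramified covering and let $U$ be a connected compact domain that avoids its branch points. Then $V$ is global over $U$.
\end{prop}
\begin{proof}
We may assume that $V$ is Galois. Around the branch points $s$ choose disjoint disks $B_s$, outside $U$, over which $V$ is a union of Kummer coverings of degree $e_s$. Apply Lemma \ref{Sheet} to these disks one after another, with $s\in B_s^-$. At each step the remaining disks lie in the image of the section, and they are still resolved. We get an \'etale covering $Z$ that consists of $X^{\an}\setminus\bigcup B_s^-$ and of open sets $R_s$ attached along the annuli $A_s$.

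Closing the end of $R_s$ by a disk gives a proper curve of positive genus. This curve has a covering whose group is the Heisenberg group modulo $e_s$, branched only at the centre of the new disk and with index $e_s$ there. Over $A_s$ it is a union of Kummer coverings of degree $e_s$. Suitable numbers of copies of these coverings and of $V$ therefore glue to an \'etale covering of $Z$. Its Galois closure over $X$ trivializes $V$ over $U$.
\end{proof}

\section{Wild coverings of small disks}\label{Disks}

The aim of this section is the following theorem.

\begin{theorem}\label{RNS}
Let $X$ satisfy $(*)$ and let $y\in X(\overline F)$. Let $\overline B$ be a sufficiently small closed disk around $y$ with boundary point $x_B$ of type $2$, and let $B$ be the residue disk of $y$ in $\overline B$. Then there are global classes $c\in H^1(\overline B,\Fp)$ such that $\sw_c(x_B)$ is arbitrarily large and $\sw_c$ has slope at most $-2$ into $B$. In particular, every open disk in $X^{\an}$ is resolved.
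\end{theorem}

The last assertion follows from the first by Lemma \ref{Conductor}(4). We use three results on curves over algebraically closed fields of characteristic $p$.
\begin{enumerate}
\item[(T)] If a smooth proper curve of genus at least $2$ that is not defined over $k$ specializes to a smooth curve over $k$, then the specialization map of fundamental groups is not an isomorphism \cite[Theorem 0.3]{Tam}.
\item[(Y)] The admissible fundamental group of a stable curve determines its dual graph \cite{Yang}.
\item[(R)] For every sufficiently large prime $\ell$, a smooth proper curve of positive genus has a connected \'etale $\Z/\ell$-covering whose Prym variety is ordinary \cite[Th\'eor\`eme 4.3.1]{Ray}. Equivalently, the covering has no non-zero regular exact form of trace zero. In genus $1$ this is trivial.
\end{enumerate}

\subsection{A first wild covering}

\begin{lemma}\label{Seed}
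There are a connected \'etale covering $X_0\to X$, a class $c\in H^1(X_0,\Fp)$ whose conductor is not identically zero, and a resolved disk in $X_0^{\an}$ on which $c$ is trivial.
\end{lemma}
\begin{proof}
Suppose that every $\Z/p$-class on every covering has conductor zero. By Lemma \ref{Conductor}(3), all wild inertia groups in all Galois coverings are then trivial. So all coverings are residually tame, and by \cite[Theorem 1.1]{Hel} they reduce to admissible coverings of the stable reduction. The specialization map onto the admissible fundamental group is thus an isomorphism. By (Y) the stable reduction is smooth, and this contradicts (T). We obtain $X_0$ and $c$.

Since $H^2(X_0,\Fp)=0$, the class $c$ lifts to a tower of $\Z/p^n$-coverings $Y_n\to X_0$. Fix a rational number $d>\max\sw_c$. Consider the open disks that are attached at distance $d$ from the minimal skeleton and point away from it. The class $c$ is trivial on them. By Lemmas \ref{Different} and \ref{Growth}, for large $n$ the different of $Y_n$ is positive outside these disks. There the subgroup of order $p$ lies in every inertia group, so $Y_n\to Y_{n-1}$ is a homeomorphism with purely inseparable residue extensions. If none of the disks were resolved, then $Y_n$ and $Y_{n-1}$ would have the same genus. This contradicts the Riemann--Hurwitz formula.
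\end{proof}

\subsection{A tree of tiles}

Apply Lemma \ref{Sheet} to the disk of Lemma \ref{Seed}. We get an \'etale covering $Z$ of $X$ with $Z^{\an}=U\cup R$. Both parts have positive total genus, and the class $c$ on $U$ is trivial on $A=U\cap R$.

Fix a prime $\ell_0\geq3$ different from $p$, and connected $\Z/\ell_0$-coverings $\widetilde U\to U$ and $\widetilde R\to R$ that split over $A$. Gluing copies of them along the copies of $A$, in the pattern of the $\ell_0$-regular tree, gives a Galois covering $\Omega\to Z^{\an}$ with group $\Z/\ell_0*\Z/\ell_0$. Let $\Gamma$ be the kernel of the map from this group to $(\Z/\ell_0)^2$. It is free, and it acts freely on the tree with quotient the complete bipartite graph on $\ell_0+\ell_0$ vertices. The curve $Z_0=\Omega/\Gamma$ is a finite \'etale covering of $X$.

Let $\Theta\subset\Omega$ be the inverse image of the minimal skeleton of $Z$. It is a skeleton with $K_\Theta\geq0$. Fix a point of type $2$ on the skeleton of $A$ and call its preimages \emph{junctions}. They cut $\Theta$ into finite connected graphs, which we call \emph{tiles}. Every tile has $\ell_0$ junctions, and these are leaves of the tile.

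By (R) there are a prime $\ell\neq p$ and a $\Z/\ell$-torsor $Z_0'\to Z_0$, lifted from an \'etale torsor of the stable reduction, that is connected with ordinary Prym variety on every residue curve of positive genus. Let $\Omega'$ be its pull-back to $\Omega$. For a subgraph $H\subset\Theta$ we write $H'$ for the part of $\Omega'$ that retracts to $H$. A class, function or form on $H'$ is \emph{new} if the sum of its $\Z/\ell$-translates is zero. The idempotent $1-\ell^{-1}\mathrm{Tr}$ projects onto the new part and does not increase supremum norms. For $x\in H$, we write $|\omega|_x$ and $\sw_e(x)$ for the maxima over the points above $x$.

We take $\overline B$ so small that $Z_0'\to X$ splits over a larger open disk. Choose a finite extension $F'$ of $F$ over which $y$, $\overline B$ and all these coverings and splittings are defined. We also require that $Z_0'$ has a split semistable model over $F'$ with the junctions among its vertices. Let $\OO'$, $\varpi$ and $k'$ be the valuation ring, a uniformizer and the residue field of $F'$, and rescale so that $\log|\varpi|=-1$. After enlarging $F'$, every junction is the midpoint of a closed segment of length $2$ in its copy of $A$.

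\begin{lemma}[Maximum principle]\label{Maximum}
Let $H$ be a finite subgraph of $\Theta$, or of a finite quotient of $\Theta$ over $Z_0$, whose boundary $\partial H$ consists of points of type $2$. Let $u=\log|dh|$ for a new function $h$ on $H'$, or $u=\sw_e$ for a new class $e$ on $H'$. Let $x\in H$ be of type $2$, with $u(x)>-\infty$ in the first case and $u(x)>0$ in the second. If $x\notin\partial H$, then $u$ has slope at least $1$ in some direction of $H$ at $x$. Moreover
\begin{equation}
u(x)\leq\max_{a\in\partial H}\bigl(u(a)-d_H(a,x)\bigr).
\end{equation}
\end{lemma}
\begin{proof}
Take a point $x'$ over $x$ at which the maximum is attained. In the second case, let $h$ be a representative of least norm at $x'$. If $g(x)>0$, then $x'$ is unique and we may take $h$ new.

In both cases $dh$ reduces to a non-zero exact form on $C_{x'}$, which has trace zero if $g(x)>0$. This form cannot be regular, and an exact form has no simple poles. So it has a pole of order at least $2$, which gives a slope of at least $1$. That direction lies in the skeleton, because the slopes in the other directions are negative.

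For the inequality, choose among the maxima of $u-d_H(x,\cdot)$ one at which $u$ is largest. By the first part it lies in $\partial H$.
\end{proof}

We fix a copy of $\widetilde U$ and call its tile \emph{central}. Let $N_r$ be the union of the tiles at most $r$ steps away from it.

\begin{lemma}\label{Barrier}
There is a piecewise linear function $b$ on $\Theta$ with $\Delta b\geq K_\Theta$ that is equal to a constant $\beta_r$ on each $\partial N_r$, and such that the differences $\beta_{r+1}-\beta_r$ are bounded.
\end{lemma}
\begin{proof}
Let $b_0$ be the continuous function that is zero on the central tile and is given as follows on any other tile. It is harmonic away from the junctions, has outgoing slope $1$ at the inner junction, and takes one common value at the outer junctions. The stabilizer of a tile permutes its junctions transitively, so the increase of $b_0$ across a tile depends only on whether the tile belongs to $\widetilde U$ or to $\widetilde R$.

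The slopes with which $b_0$ arrives at the $\ell_0-1\geq2$ outer junctions are positive and add up to $1$. Hence $\Delta b_0$ is bounded below by a positive constant at the junctions. Let $\varphi$ vanish at the junctions and satisfy $\Delta\varphi=K_\Theta$ elsewhere. Then $b=Cb_0+\varphi$ works for large $C$.
\end{proof}

\subsection{Classes with large conductor}

For an oriented junction $j$, let $H(j,n)$ be the union of the tiles that lie at most $n$ steps ahead of $j$. Its boundary consists of $j$ and of the junctions at depth $n$.

\begin{prop}\label{Signal}
There is an integer $C_0\geq1$ with the following property. For all positive integers $2m<n<S_0$, there are an oriented junction $j_0$, a new class $e\in H^1(H(j_0,n)',\Fp)$ and a rational number $S\geq S_0$ such that:
\begin{enumerate}
\item $\sw_e\leq S$ everywhere, and $\sw_e\leq S-n$ at the junctions of depth $n$;
\item $\sw_e\geq S-2C_0m$ at some junction of depth $2m$;
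\item $e$ is trivialized by the pull-back of a finite \'etale covering of $X$.
\end{enumerate}
\end{prop}
\begin{proof}
Put $\rho_i=i(S_0+2)$ and let $\nu$ be a large integer. Choose a subgroup $\Gamma_1\subset\Gamma$ of finite index such that $N_{\rho_\nu+n+1}$ embeds in $\Omega/\Gamma_1$. Let $Y\to\Omega/\Gamma_1$ be the $\Z/\ell$-torsor that is trivial on the central copy of $\widetilde U$ and agrees with $\Omega'/\Gamma_1$ elsewhere. This is a finite \'etale covering of $X$.

For any \'etale Galois covering of $Y$, Lemmas \ref{Different} and \ref{Barrier} show that $\delta+b$ is subharmonic on the skeleton above $N_{\rho_\nu+n}$. Indeed, passing to $Y$ multiplies both $\Delta b$ and the canonical divisor by the local degree. Therefore
\begin{equation}\label{Monotone}
\max_{N_r}(\delta+b)=\beta_r+\max_{\partial N_r}\delta\qquad(r\leq\rho_\nu+n).
\end{equation}

Let $c_1\in H^1(Y,\Fp)$ be a new class that equals $c$ on one sheet over the central $\widetilde U$, equals $-c$ on another, and is trivial on the rest of $Y$. We try to construct new classes $c_i\in H^1(Y,\Z/p^i)$, for $i\leq\nu$, that reduce to $c_1$ over the central tile and are trivial over the closure $O_i$ of the complement of $N_{\rho_i}$.

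Given $c_i$, lift it to a new class $c_{i+1}$, using $H^2(Y,\Fp)=0$. Over $O_i$ this lift is induced by a new $\Fp$-class $e$. Let $S$ be the maximum of $\sw_e$ on $\partial N_{\rho_i}$. By Lemma \ref{Maximum},
\begin{equation}\label{Decay}
\sw_e(x)\leq\max\bigl(0,\,S-d(x,\partial N_{\rho_i})\bigr)\qquad(x\in O_i).
\end{equation}
Suppose that $S<S_0$. Then $e$ has conductor zero on the annuli through $\partial N_{\rho_{i+1}}$, so $c_{i+1}$ is trivial on them. We replace $c_{i+1}$ by the trivial torsor beyond these annuli, project to the new part, and continue.

This cannot go on until $i=\nu$ if $\nu$ is large. Indeed, the different of $c_\nu$ would vanish on $\partial N_{\rho_\nu}$. By \eqref{Monotone}, it would be bounded on the central tile by a linear function of $\nu$, contrary to Lemma \ref{Growth}.

So $S\geq S_0$ at some step $i$. Over $O_i$ the different of $c_{i+1}$ is $(1-1/p)\sw_e$. By \eqref{Monotone}, some junction in $\partial N_{\rho_i+2m}$ has $\sw_e\geq S-2C_0m$, where $C_0$ depends only on $b$. Let $j_0\in\partial N_{\rho_i}$ be the junction that separates it from the centre. Then (2) holds, (1) follows from \eqref{Decay}, and the covering $c_{i+1}$ gives (3).
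\end{proof}

\subsection{The counting argument}

The class $e$ is defined over an extension of $F'$ that we do not control. The next lemma compensates for this. Fix a coordinate $z$ over $F'$ that identifies $\overline B$ with the unit disk and $y$ with $0$. For a lift $y'\in\Omega'$ of $y$, we write $\omega(y')$ for the value of $\omega/dz$ at $y'$. Its absolute value is at most the norm of $\omega$ at the retraction of $y'$.

Let $H=H(j_0,n)$ and let $j_0,j_1,\dots,j_m$ be consecutive junctions, with $j_i$ at depth $i$. Let $q$ be a positive even integer with $n>m(q+1)$. Let $G_i$ be the union of the tiles of $H$ that lie ahead of $j_i$ and have depth at most $n-iq$.

\begin{lemma}\label{Rank}
Put $J=2\ell q$ and $M=mq/2$. Let $h$ be a new function on $H'$, defined over a finite extension of $F'$, with $|dh|\leq1$ on $H$. Then the values of $dh$ at the lifts of $y$ in $G_m'$ lie, modulo $\varpi^M$, in an additive group of order at most $|k'|^{JM}$.
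\end{lemma}
\begin{proof}
Let $E$ be the $F'$-vector space of differentials of new functions on $H'$ that are defined over $F'$. Let $\|\cdot\|_i$ be the supremum norm on $G_i$.

Above the segment of length $1$ just behind $j_{i+1}$ there are $\ell$ annuli. On each of them write $\omega=\sum a_rw^r\,dw/w$, with $|w|$ increasing in the backward direction. The conditions $a_1=\dots=a_q=0$ define a subspace $E_i\subset E$ of codimension at most $\ell q$. We claim that
\begin{equation}\label{Contraction}
\|\omega\|_{i+1}\leq|\varpi|^q\|\omega\|_i\qquad(\omega\in E_i).
\end{equation}
Apply Lemma \ref{Maximum} to the part of $G_i$ ahead of $j_{i+1}$. It shows that it suffices to prove this bound at $j_{i+1}$. It also proves the bound there if $\log|\omega|$ increases in the forward direction. Otherwise $\log|\omega|$ increases in the backward direction. The slope is then larger than $q$, and the bound follows from convexity on the annulus.

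Let $V\subset E$ have dimension $J$, and let $V_i$ be its unit ball for $\|\cdot\|_i$. By \eqref{Contraction}, the lattice $V_{i+1}$ contains $V_i+\varpi^{-q}(V_i\cap E_i)$, and $V_i\cap E_i$ is a saturated sublattice of rank at least $J/2$. So $V_m/V_0$ has length at least $mqJ/2=JM$. Hence some vector of $V_0\setminus\varpi V_0$ lies in $\varpi^MV_m$.

Let $E^\circ$ be the unit ball of $E$ for $\|\cdot\|_0$, and let $\mathcal M$ be its image under evaluation modulo $\varpi^M$ at all lifts of $y$ in $G'_m$. Suppose that $J$ elements of $E^\circ$ have independent images in $\mathcal M/\varpi\mathcal M$. They form a basis of $V_0$, where $V$ is their span. Then no vector of $V_0\setminus\varpi V_0$ maps to zero in $\mathcal M$, which contradicts the previous paragraph. So $\mathcal M$ has generators $v_1,\dots,v_J$.

The norms at the vertices are given by the dualizing sheaf of a semistable model over $\OO'$, which commutes with base change. If $h$ is defined over $F_1$, we therefore have $dh\in E^\circ\otimes_{\OO'}\OO_{F_1}$. Its vector of values is $\sum\lambda_rv_r$ modulo $\varpi^M$, for some $\lambda_r\in\OO_{F_1}$. All its entries lie in the image of $\sum_r\OO'\lambda_r$.
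\end{proof}

\begin{proof}[Proof of Theorem \ref{RNS}]
\emph{Step 1: the constants.} Put $C_1=4C_0$, $q=4C_0+2$, $J=2\ell q$ and $\epsilon=1/(4\ell_0^2(C_1+1))$. Choose an integer $N$ with
\begin{equation}\label{ChoiceN}
p^{\epsilon N}>|k'|^{\ell Jq/2}.
\end{equation}
Fix a lift of $\overline B$ to $\Omega$. There are $2\ell_0^2$ orbits of oriented junctions under $\Gamma$. Every half-tree contains a junction of each orbit that points towards its root. We can therefore choose a finite connected union of tiles $W$ with the following two properties:
\begin{itemize}
\item the lifted disk retracts to the interior of $W$;
\item for each orbit, $\partial W$ contains $N$ junctions that belong to this orbit when oriented into $W$, at mutual distances greater than $C_1+1$.
\end{itemize}
We now take $m$ large in terms of $W$, then $n$ large in terms of $m$, and then $S_0$ large in terms of $n$. We put $M=mq/2=(2C_0+1)m$.

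\emph{Step 2: a slowly decaying form.} Take $e$, $S$ and $H=H(j_0,n)$ from Proposition \ref{Signal}. Up to isomorphism there are finitely many possibilities for the affinoid $H'$. By Lemma \ref{Conductor}(5), the class $e$ therefore has a new representative $h$ with
\begin{equation}\label{Threshold}
\tfrac1p\log\|h\|<S-n .
\end{equation}
By density we may assume that $h$ is defined over a finite extension of $F'$. Let $\eta=\lambda^{-1}dh$, where $\lambda\in\overline F$ and $\log|\lambda|=S$. Let $j_0,\dots,j_{2m}$ be the consecutive junctions leading to the one in Proposition \ref{Signal}(2), and put $r_i=\log|\eta|_{j_i}$.

By Lemma \ref{Conductor}(2), we have $\log|\eta|\leq0$ on $H$, $\log|\eta|\leq-n$ at depth $n$, and $r_{2m}\geq-2C_0m$. Lemma \ref{Maximum} gives
\begin{equation}\label{Ahead}
\log|\eta|_x\leq\max\bigl(r_i-d(j_i,x),\,-n\bigr)\qquad\text{for $x$ ahead of $j_i$}.
\end{equation}
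In particular $r_{i+1}\leq r_i-1$, and all $r_i$ lie in $[-2C_0m,0]$. So at least half of the indices $m\leq i<2m$ satisfy $r_{i+1}\geq r_i-C_1$. Among these, choose a set $I$ with $|I|\geq\epsilon m$ such that the indices are congruent modulo $C_1+1$ and the forward oriented junctions $j_i$ lie in one orbit.

Let $\mathcal A\subset\partial W$ be the set of $N$ junctions chosen for this orbit. For $i\in I$ and $a\in\mathcal A$, let $\gamma_{i,a}\in\Gamma$ map $a$ to $j_i$. Then $\gamma_{i,a}W$ lies ahead of $j_i$, and it is contained in $G_m$ because $n$ is large. For $\mathbf b=(b_{i,a})\in\Fp^{I\times\mathcal A}$ we put
\begin{equation}
\eta_{\mathbf b}=\sum_{i,a}b_{i,a}\,\gamma_{i,a}^*\eta\quad\text{on }W'.
\end{equation}

\emph{Step 3: a lower bound.} Let $\mathbf b\neq0$, and choose $(i,a)$ with $b_{i,a}\neq0$ and $i$ minimal. By \eqref{Ahead} we have $\log|\eta_{\mathbf b}|\leq r_i$ on $W$.

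Let $a^+$ be the point of $W$ at distance $1$ from $a$. By Lemma \ref{Maximum}, the term $(i,a)$ has logarithmic norm at least $r_{i+1}\geq r_i-C_1$ at $a^+$. By \eqref{Ahead}, all other terms are smaller than $r_i-C_1$ there. For the terms $(i',a')$ with $i'>i$ this holds because $r_{i'}<r_i-C_1$. For the terms $(i,a')$ it holds because $d(a',a^+)>C_1$. So $\log|\eta_{\mathbf b}|\geq r_i-C_1$ at some point above $a^+$.

The component of $W'$ that contains this point also contains a lift $\overline B{}'$ of our disk. Extend its skeleton to the boundary point $x_B'$ of this lift. On this fixed graph, the function $v=r_i-\log|\eta_{\mathbf b}|$ is non-negative. By \eqref{Slope}, it becomes superharmonic away from $\partial W$ after adding a fixed non-negative function. The complement of the boundary is connected, and the values of a non-negative superharmonic function at two of its points are comparable. Since $v\leq C_1$ above $a^+$, we get $v(x_B')\leq C_2$, with $C_2$ independent of $m$. For $m>C_2$ this gives
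\begin{equation}\label{Lower}
\log|\eta_{\mathbf b}|_{x_B'}\geq-2C_0m-C_2>-M .
\end{equation}

\emph{Step 4: a zero.} Evaluate $\eta_{\mathbf b}$ modulo $\varpi^M$ at the $\ell$ points above the centre of the lifted disk. By Lemma \ref{Rank}, this is a homomorphism from $\Fp^{I\times\mathcal A}$ to a group of order at most $|k'|^{\ell JM}$. By \eqref{ChoiceN}, its kernel contains some $\mathbf b\neq0$. By \eqref{Lower}, the function $\eta_{\mathbf b}/dz$ is strictly smaller at the centre of $\overline B{}'$ than at $x_B'$. It thus has a zero in the residue disk of the centre, and $\log|\eta_{\mathbf b}|$ has slope at most $-2$ into that disk.

Identify $\overline B{}'$ with $\overline B$. The class $\sum b_{i,a}\gamma_{i,a}^*e$ is global on it by Proposition \ref{Signal}(3). It has a representative of norm at most $\|h\|$ with differential $\lambda\eta_{\mathbf b}$. By \eqref{Threshold}, \eqref{Lower} and Lemma \ref{Conductor}(2), its conductor near $x_B$ is $S+\log|\eta_{\mathbf b}|$. This exceeds $S_0-M$ at $x_B$ and has the required slope.
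\end{proof}

\section{Decomposition groups of points and affinoids}\label{Decomposition}

In this section we prove Theorem \ref{Injective}. We first treat Artin--Schreier coverings, by finding them inside tamely ramified ones.

\begin{lemma}\label{ASGlobal}
Let $X$ satisfy $(*)$, and let $g$ be a rational function without poles on a connected compact domain $U$. Then the covering $w^p-w=g$ of $U$ is global.
\end{lemma}
\begin{proof}
For a prime $\ell\geq5$ different from $p$, the curve $v^\ell=z(z-1)(z-t)$ satisfies $(*)$, and its \'etale coverings are tamely ramified over $\mathbf P^1$. Apply Theorem \ref{RNS} to a disk of this curve that maps isomorphically onto a disk $\overline B\subset\mathbf A^1$. We get a class $c$ on $\overline B$ that is trivialized by a tamely ramified covering $V\to\mathbf P^1$, \'etale over $\overline B$, and whose conductor $s$ at the boundary exceeds $\log^+\|g\|_U$.

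Represent $c$ by a polynomial $h$ with $\|h\|=\|dh\|=e^s$. For a general point $a\in\overline B$, the function $h-h(a)$ maps the residue disk of $a$ isomorphically onto the open disk of radius $e^s$. Approximate the inverse by a polynomial $\psi$. Then $\psi\circ g$ maps $U$ into $\overline B$, and $h\circ\psi\circ g-h(a)-g$ has norm less than $1$ on $U$. So $g$ represents the pull-back of $c$.

The pull-back of $V$ along $\psi\circ g$ is a tamely ramified covering of $X$ that is \'etale over $U$ and trivializes this class. It is global over $U$ by Theorem \ref{RNS} and Proposition \ref{TameGlobal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Injective}]
(1) After passing to a covering, we may assume that $X$ satisfies $(*)$ and that $D=\emptyset$. Let $x$ be a point that is not of type $1$. Choose compatible points $y$ above $x$ in all \'etale coverings $Y$, and let $L$ be the union of the fields $\HH(y)$. We have to show that $L$ is separably closed.

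Rational functions are dense in $\HH(y)$. By Lemma \ref{ASGlobal} and Proposition \ref{TameGlobal}, applied to the curves $Y$, the field $L$ has no Artin--Schreier extensions and no Kummer extensions. For points of type $3$ and $4$ the absolute Galois group is prosolvable, and we are done.

Let $x$ be of type $2$. The residue field $\tilde L$ has no non-trivial solvable extensions either. A finite separable extension of $\tilde L$ comes from a branched covering of some $C_y$. The local Galois groups at the branch points are solvable, and every local Kummer or Artin--Schreier extension is induced by a global one. So this covering becomes \'etale over some $C_{y'}$. It then extends to an \'etale covering of the special fibre of a semistable model in which $C_{y'}$ is a component, trivial on the other components, and this covering lifts. Hence $\tilde L$ is separably closed. As $L$ is henselian with divisible value group, its absolute Galois group is a pro-$p$ group, and it is therefore trivial.

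(2) Let $V\to U$ be finite \'etale. By (1), every point of $U$ has a neighbourhood over which $V$ is trivialized by some Galois covering of $(X,D)$. By compactness, a single Galois covering $Y$ does this everywhere. The pull-back of $V$ to each component of $Y\times_XU$ is then a finite topological covering. The topological fundamental group of such a component is a free factor of that of $Y^{\an}$. So a further finite topological covering of $Y$ trivializes $V$.
\end{proof}

\begin{rem}\label{Realization}
An open subgroup of a closed subgroup of $\pi(X,D)$ is cut out by an open subgroup of $\pi(X,D)$. Thus every finite separable extension of $\HH(x)$ is the completed residue field of a point of some covering of $(X,D)$. Likewise, every connected finite \'etale covering of $U$ is a component of the restriction of such a covering.
\end{rem}

\section{Reconstruction of the curve}\label{Reconstruction}

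In this section we prove Theorems \ref{Main} and \ref{Tempered}. We keep the notation of Theorem \ref{Main} and write $\pi_i=\pi(X_i,D_i)$. The letters $Y_1$ and $Y_2$ denote coverings that correspond under $\alpha$, and $\ell$ denotes a prime different from $p$. The group $\pi_i$ acts on the compact space $\widetilde X_i=\varprojlim Y_i^{\an}$. We write $G_{\tilde x}$ for the stabilizer of a point $\tilde x$.

We will use the following standard description of the classes in $H^1(\pi_Y,\Z/\ell)$. Such a class ramifies along the support of a $\Z/\ell$-valued flow on the skeleton, including its rays to the marked points. Elsewhere it is non-split only at points of positive genus. Every simple cycle, and every simple path between two marked points, is exactly the non-split locus of some class. The classes that split outside a given point $y$ of type $2$, modulo those that split everywhere, form the group $H^1(C_y,\Z/\ell)$.

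\subsection{The topology}

\begin{lemma}\label{Toric}
If $\alpha$ preserves toric ranks, then it preserves the groups $\DD(Y)$.
\end{lemma}
\begin{proof}
Otherwise there is, up to symmetry, a Galois covering $Y_2'\to Y_2$ that is topological while $Y_1'\to Y_1$ is not. Some element $\sigma\neq1$ then fixes a point of $Y_1'^{\an}$. Retracting to a skeleton, we see that it fixes a point of type $2$. We replace $Y_i$ by $Y_i'/\langle\sigma\rangle$ and let $y\in Y_1^{\an}$ be the image of the fixed point. By Remark \ref{Realization}, after a base change whose local degree at $y$ is prime to the order of $\sigma$, we may assume that $g(y)>0$.

Take $\ell$ prime to the order of $\sigma$, and a $\Z/\ell$-covering of $Y_1$ that is non-split only at $y$. Its composite $Y_1''$ with $Y_1'$ is cyclic over $Y_1$. A generator has exactly one fixed point on $Y_1''^{\an}$ and has none on $Y_2''^{\an}$. By the Lefschetz formula for finite graphs, its traces on the first rational homology groups of these two spaces differ.

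But a rational representation of a cyclic group is determined by the dimensions of the invariants of its subgroups. These dimensions are the toric ranks of the intermediate coverings, which gives a contradiction.
\end{proof}

From now on we assume that $\alpha$ satisfies condition (2) of Theorem \ref{Main}.

\begin{lemma}\label{TypeTwo}
There is a unique bijection $f$ between the points of type $2$ of $\widetilde X_1$ and $\widetilde X_2$ such that $\alpha(G_{\tilde x})=G_{f(\tilde x)}$. It is $\alpha$-equivariant.
\end{lemma}
\begin{proof}
Two distinct points of type $2$ have distinct images of positive genus in some covering. So there are no inclusions between their stabilizers. By symmetry, it now suffices to show that $\alpha(G_{\tilde x})$ fixes a point of type $2$.

Let $Y_1$ be Galois. Since $G_{\tilde x}\cap\pi_{Y_1}\subset\DD(Y_1)$, the group $\alpha(G_{\tilde x})$ has finite image in $\pi_2/\DD(Y_2)$. The latter acts on the profinite tree formed by the finite coverings of the subdivided skeleton of $Y_2$. A finite group acting on a profinite tree fixes a vertex \cite[Theorem 2.10]{ZM}. Hence $\alpha(G_{\tilde x})$ has a fixed point on every $Y_2^{\an}$, and by compactness it has one on $\widetilde X_2$.

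By Theorem \ref{Injective}, the group $G_{\tilde x}$ surjects onto the absolute Galois group of $k(C_x)$, so it is not prosolvable. The stabilizers of points of type $1$, $3$ and $4$ are prosolvable. So the fixed point is of type $2$.
\end{proof}

\begin{prop}\label{Homeo}
The map $f$ induces compatible homeomorphisms $Y_1^{\an}\to Y_2^{\an}$. They preserve the genera of points and the sets of marked points.
\end{prop}
\begin{proof}
The \emph{support} of a class in $H^1(\pi_Y,\Z/\ell)$ is the set of points of type $2$ at which it is non-split. Supports are preserved by $f$, and the classes supported at a single point show that genera are preserved. The minimal infinite supports are given by the simple cycles and the simple paths between marked points. Let us call the image in $Y$ of a minimal infinite support on a covering of $Y$ a \emph{circuit}. Then $f$ preserves circuits, and every circuit is the set of points of type $2$ of a connected set.

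Conversely, the points of type $2$ of an arc with endpoints $x,x'$ of type $2$ form a circuit. To see this, consider near $x$ a covering $w^\ell=g$, where the reduction of $g$ is not an $\ell$-th power and has the value $1$ in the direction of the arc. Do the same at $x'$, and use the trivial covering in between. We get a covering of a neighbourhood of the arc that contains a simple cycle mapping onto the arc. By Remark \ref{Realization}, this cycle occurs in a covering of $Y$.

Let $Q$ be a finite set of points of type $2$. Two other such points lie in the same component of $Y^{\an}\setminus Q$ if and only if they lie on a circuit that avoids $Q$. So $f$ preserves these components. It preserves their closures as well, since the boundary of a component is the smallest $Q$ that defines it.

These components form a basis of the topology, and if two of their closures meet, then they share a point of type $2$. By compactness, two sets of points of type $2$ have disjoint closures if and only if their images under $f$ do. By Taimanov's extension theorem \cite[Theorem 3.2.1]{Eng}, the bijection $f$ and its inverse extend continuously.

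Finally, the marked points are the points of valence one whose stabilizers are not pro-$p$ groups.
\end{proof}

\subsection{The metric}

By Proposition \ref{Homeo}, the map $f$ preserves disks, skeleta and connected strict affinoid domains. Let $U\subset Y_1^{\an}$ be such an affinoid without marked points. By Theorem \ref{Injective}, the group $\pi_1(U)$ is the stabilizer in $\pi_{Y_1}$ of a component of the inverse image of $U$ in $\widetilde X_1$. So $\alpha$ induces an isomorphism
\begin{equation}
T:H^1(U,\Fp)\longrightarrow H^1(f(U),\Fp).
\end{equation}
The coverings $c$ and $Tc$ are homeomorphic over $f$, by a map that preserves genera.

\begin{prop}\label{Metric}
There is a constant $\kappa>0$ such that $f:Y_1^{\an}\to Y_2^{\an}$ multiplies lengths by $\kappa$, and $\sw_{Tc}\circ f=\kappa\,\sw_c$ for all $U$ and $c$. In particular $f$ induces a bijection $Y_1(K)\to Y_2(K)$.
\end{prop}
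\begin{proof}
A class is non-split at a point of type $3$ if and only if its conductor is positive there. So $f$ preserves the closure of the locus of positive conductor. By Lemma \ref{Conductor}(4), it also preserves the slopes of conductors into disks.

First let $U$ be a closed unit disk with coordinate $z$. Consider the segment of length $s$ that runs from the boundary towards $u\in U(K)$, and let $\lambda_u(s)$ be the length of its image. If $\log|a|=s$, then the conductor of $az$ falls to zero with slope $-1$ along each of these segments. Hence $\lambda_u(s)$ is the conductor of the corresponding class at the boundary of $f(U)$, and it does not depend on $u$.

If $p\nmid m$ and $\log|a|=ms$, then the conductor of $az^m$ has slope $-m$ towards $0$ and slope $-1$ towards $1$. This gives $m\lambda(s)=\lambda(ms)$. Since $\lambda$ is monotone, it is linear. So $f$ multiplies lengths by a constant $\kappa(B)$ on every open disk $B$ without marked points.

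Let $x$ be of type $2$, with $\sw_c(x)>0$. On all but finitely many residue disks $B$ at $x$, the conductor falls to zero with slope $-1$. So $\sw_{Tc}(f(x))=\kappa(B)\sw_c(x)$. Hence $\kappa(B)$ has the same value $\kappa(x)$ for almost all $B$. By symmetry, the formula $\sw_{Tc}(f(x))=\kappa(x)\sw_c(x)$ holds for all $c$.

Now take a segment in the skeleton of an annulus, and a rational function $h$ that approximates a coordinate of the annulus. Then $v=\log|dh|$ has slope $\pm1$ on the segment. For large $|a|$, the conductor of $ah$ is $\log|a|+v$. Therefore
\[
\bigl(\kappa\cdot(\log|a|+v)\bigr)\circ f^{-1}
\]
is piecewise linear with integer slopes on the image of the segment. Since $\log|a|$ can vary by arbitrarily small amounts, $\kappa$ is constant on the segment. It is thus constant on $Y_1^{\an}$.

The strictly monotone function $\kappa v\circ f^{-1}$ has integer slopes, so $f$ stretches lengths by at most $\kappa$. The same argument for $f^{-1}$ gives equality. The points of type $1$ are those at infinite distance from the points of type $2$.
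\end{proof}

\subsection{The function field}

\begin{prop}\label{Functions}
For every non-constant $g\in K(Y_1)$ there is a unique $\Phi(g)\in K(Y_2)$ with
\begin{equation}
\mathrm{div}\,\Phi(g)=p\,f_*\mathrm{div}(g)\qquad\text{and}\qquad\mathrm{div}(1-\Phi(g))=p\,f_*\mathrm{div}(1-g).
\end{equation}
It satisfies $|\Phi(g)|\circ f=|g|^{p\kappa}$.
\end{prop}
\begin{proof}
Uniqueness is clear. Choose $z\in K(Y_1)$ with $dz\neq0$, and put
\[
h_0=g^pz,\qquad h_1=(1-g)^pz,\qquad h_2=h_0+h_1=z .
\]
Let $P$ be the set that consists of the marked points and of the zeros and poles of $g$, $1-g$, $z$ and $dz$. Let $\Sigma$ be a skeleton of $(Y_1,P)$. Truncating its rays at length $r$ gives a finite graph $\Sigma_r$ and an affinoid $U_r=\tau^{-1}(\Sigma_r)$.

Fix $r$ and let $a\in K$ be large. By Proposition \ref{Metric} and Lemma \ref{Conductor}(5), the images under $T$ of the classes of $ah_0$ and $ah_1$ have representatives $h_0'$ and $h_1'$ on $f(U_r)$ of norm $O(|a|^\kappa)$. Their sum $h_2'$ represents the image of the class of $ah_2$. By Lemma \ref{Conductor}(2),
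\[
|dh_i'|\circ f=|a\,dh_i|^\kappa\quad\text{on }\Sigma_r\qquad(i=0,1,2).
\]
The Laplacians and the canonical divisors on both sides agree. So by \eqref{Slope}, the forms $dh_i'$ have no zeros over the interior of $f(\Sigma_r)$. There $R_r=dh_0'/dh_2'$ and $1-R_r=dh_1'/dh_2'$ are units, and
\begin{equation}\label{Norms}
|R_r|\circ f=|g|^{p\kappa},\qquad|1-R_r|\circ f=|1-g|^{p\kappa}.
\end{equation}

We claim that the $R_r$ converge as $r\to\infty$. For $r'>r$, the quotient $Q=R_{r'}/R_r$ has absolute value $1$. Let $\mu$ be its value at a fixed $K$-point outside $f(P)$. If $Q$ is not constant, then $\log|Q-\mu|$ is subharmonic and not harmonic on $f(\Sigma_{r/2})$. So it attains its maximum on this graph at an end point where its outward slope is at least $1$. By convexity along the ray, we get $|Q-\mu|\leq e^{-\kappa r/2}$ on $f(U_{r/2})$.

At the end of the truncated ray towards a zero of $1-g$, both $R_r$ and $R_{r'}$ are close to $1$, by \eqref{Norms}. So $Q$ tends to $1$ uniformly on $f(U_{r/2})$, which proves the claim.

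The limit $\Phi(g)$ is analytic outside $f(P)$ and satisfies \eqref{Norms}. Since $f$ multiplies lengths by $\kappa$, it is meromorphic at the points of $f(P)$, and both $\Phi(g)$ and $1-\Phi(g)$ have the stated orders there. It is therefore a rational function.
\end{proof}

\begin{prop}\label{Field}
The bijection $f:Y_1(K)\to Y_2(K)$ is induced by a unique isomorphism of schemes. This isomorphism is continuous on $K$.
\end{prop}
\begin{proof}
Put $\Phi(g)=1$ for non-zero constants $g$, for the moment. By comparing divisors, we see that $\Phi$ is multiplicative up to constants. For non-constant $g$ we have $\Phi(g)(f(y))=1$ if and only if $g(y)=1$. Applying this to the multiples of $g$, we find for $y\neq y'$ that the two homomorphisms
\[
g\mapsto\frac{g(y)}{g(y')},\qquad g\mapsto\frac{\Phi(g)(f(y))}{\Phi(g)(f(y'))}
\]
have the same kernel on the functions that are units at $y$ and $y'$. So the second is the first followed by an injective homomorphism $\iota_{y,y'}:K^*\to K^*$.

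The values of a function at three points can be prescribed. Hence $\iota_{y,y''}(uv)=\iota_{y,y'}(u)\iota_{y',y''}(v)$ for all $u,v\in K^*$, and so $\iota=\iota_{y,y'}$ does not depend on the points. Put $\iota(0)=0$ and choose $y'$ with $g(y')=1$. We get
\begin{equation}\label{Values}
\Phi(g)\circ f=\iota\circ g
\end{equation}
for all non-constant $g$.

By uniqueness, $\Phi(1-g)=1-\Phi(g)$. So $\iota(1-u)=1-\iota(u)$, and $\iota$ is a field homomorphism. It is surjective by \eqref{Values}, and $|\iota(u)|=|u|^{p\kappa}$.

We now redefine $\Phi$ to be $\iota$ on constants. By \eqref{Values}, it is a field embedding $K(Y_1)\to K(Y_2)$. The corresponding finite morphism is $f^{-1}$ on closed points and has ramification index $p$ everywhere. So it is purely inseparable of degree $p$, and $g\mapsto\Phi(g)^{1/p}$ is the required isomorphism.

For uniqueness, consider an automorphism of the scheme $Y_1$ that fixes all closed points. It multiplies both $g$ and $1-g$ by constants, for every non-constant $g$. So it is the identity.
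\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{Main}]
A continuous automorphism of $K$ raises the absolute value to a power. An element of $\Isom_c$ therefore induces homeomorphisms between the analytifications of corresponding coverings, and (3) implies (1). By Lemma \ref{Toric}, (1) implies (2).

Assume (2). Proposition \ref{Field} gives isomorphisms $Y_1\to Y_2$ for all corresponding coverings, and they preserve the marked points. By their uniqueness, they are $\alpha$-equivariant on Galois coverings and compatible with quotients. They thus define an $\alpha$-equivariant isomorphism of universal coverings over an element of $\Isom_c((X_1,D_1),(X_2,D_2))$. This proves (3).

Suppose finally that an automorphism of $(X_1,D_1)$ in $\Isom_c$ induces an inner automorphism of $\pi_1$. Then it has a lift to the universal covering that commutes with $\pi_1$. By the uniqueness in Lemma \ref{TypeTwo}, this lift fixes all points of type $2$, and hence all points. It is the identity by Proposition \ref{Field}.
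\end{proof}

\begin{proof}[Proof of Theorem \ref{Tempered}]
The group $\DD(Y)$ is the closure in $\pi_Y$ of the subgroup generated by the compact subgroups of the tempered group of $Y$. Indeed, compact subgroups map trivially to a discrete free group, and a Galois covering in which all stabilizers of points are trivial is topological.

So the profinite completion of an isomorphism of tempered groups satisfies condition (2) of Theorem \ref{Main}. It is therefore induced by a unique element of $\Isom_c$, up to conjugation by some $\gamma\in\pi_2$. This element $\gamma$ normalizes $\pi^{\temp}(X_2,D_2)$, and it remains to show that it lies in this subgroup.

By Remark \ref{Realization}, the Galois coverings $Y$ of toric rank at least $2$ are cofinal. A free group of finite rank at least $2$ is its own normalizer in its profinite completion \cite[Lemma 3.2.1]{AndGT}, \cite[Lemma 6.1]{Moc}. The same then holds for the finite extension $\Gal(Y^\infty/X_2)$ of such a group. So $\gamma$ lies in each of these groups, and hence in their inverse limit.
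\end{proof}

\begin{proof}[Proof of Corollary \ref{Galois}]
By Theorem \ref{Tempered}, the group in question consists of the automorphisms of the scheme $\mathbf P^1_K$ that are continuous on $K$ and fix $0$, $1$, $\infty$ and $t$. Such an automorphism fixes the coordinate, so it is given by a continuous automorphism of $K$ that fixes $t$. These form the group $\mathrm{Aut}(\overline F/F)=\Gal(F^{\mathrm{sep}}/F)$.
\end{proof}

\begin{thebibliography}{Tam04b}

\bibitem[And03a]{AndGT} Y. Andr\'e, On a geometric description of $\Gal(\overline{\mathbf Q}_p/\mathbf Q_p)$ and a $p$-adic avatar of $\widehat{GT}$, \emph{Duke Math. J.} 119 (2003).

\bibitem[And03b]{And} Y. Andr\'e, \emph{Period mappings and differential equations. From $\mathbf C$ to $\mathbf C_p$}, MSJ Memoirs 12, 2003.

\bibitem[BPR13]{BPR} M. Baker, S. Payne and J. Rabinoff, On the structure of non-archimedean analytic curves, \emph{Contemp. Math.} 605 (2013).

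\bibitem[Ber93]{Ber} V. Berkovich, \'Etale cohomology for non-Archimedean analytic spaces, \emph{Publ. Math. IH\'ES} 78 (1993).

\bibitem[CTT16]{CTT} A. Cohen, M. Temkin and D. Trushin, Morphisms of Berkovich curves and the different function, \emph{Adv. Math.} 303 (2016).

\bibitem[Eng89]{Eng} R. Engelking, \emph{General topology}, Heldermann, 1989.

\bibitem[Hel18]{Hel} P. A. Helminck, Skeletal filtrations of the fundamental group of a non-archimedean curve, arXiv:1808.03541.

\bibitem[Lep10]{Lep10} E. Lepage, Tempered fundamental group and metric graph of a Mumford curve, \emph{Publ. RIMS} 46 (2010).

\bibitem[Lep13]{Lep13} E. Lepage, Resolution of nonsingularities for Mumford curves, \emph{Publ. RIMS} 49 (2013).

\bibitem[Lep23]{Lep23} E. Lepage, Resolution of non-singularities and the absolute anabelian conjecture, arXiv:2306.07058.

\bibitem[Moc06]{Moc} S. Mochizuki, Semi-graphs of anabelioids, \emph{Publ. RIMS} 42 (2006).

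\bibitem[MT23]{MT} S. Mochizuki and S. Tsujimura, Resolution of nonsingularities, point-theoreticity, and metric-admissibility for $p$-adic hyperbolic curves, RIMS preprint, 2023.

\bibitem[OAI26]{OAI} OpenAI, \'Etale covers with a prescribed exterior sheet, preprint, September 2026, github.com/openai/math.

\bibitem[Por26]{Por} W. Porowski, Families of curves separating points, arXiv:2607.27746.

\bibitem[Ray82]{Ray} M. Raynaud, Sections des fibr\'es vectoriels sur une courbe, \emph{Bull. Soc. Math. France} 110 (1982).

\bibitem[Tam04a]{Tam} A. Tamagawa, Finiteness of isomorphism classes of curves in positive characteristic with prescribed fundamental groups, \emph{J. Algebraic Geom.} 13 (2004).

\bibitem[Tam04b]{TamRNS} A. Tamagawa, Resolution of nonsingularities of families of curves, \emph{Publ. RIMS} 40 (2004).

\bibitem[TT22]{TT} M. Temkin and I. Tyomkin, Reduction and lifting problem for differential forms on Berkovich curves, \emph{Adv. Math.} 397 (2022).

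\bibitem[Tsu20]{Tsu} S. Tsujimura, Combinatorial Belyi cuspidalization and arithmetic subquotients of the Grothendieck--Teichm\"uller group, \emph{Publ. RIMS} 56 (2020).

\bibitem[Uch77]{Uch} K. Uchida, Isomorphisms of Galois groups of algebraic function fields, \emph{Ann. of Math.} 106 (1977).

\bibitem[Yan18]{Yang} Y. Yang, On the admissible fundamental groups of curves over algebraically closed fields of characteristic $p>0$, \emph{Publ. RIMS} 54 (2018), 649--678.

\bibitem[ZM89]{ZM} P. A. Zalesskii and O. V. Mel'nikov, Subgroups of profinite groups acting on trees, \emph{Math. USSR-Sb.} 63 (1989).

\end{thebibliography}

\end{document}
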